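\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\def\R{\mathbb{R}}
\def\N{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\ep{\epsilon}
\def\la{\lambda}
\def\Ran{\operatorname{Ran}}
\def\Hm{H^{\mathrm{mod}}}

\begin{document}
\title{A Converse to the Weyl Law: Schr\"odinger Operators on $\R^3$ with Prescribed Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every sequence $\la_1<\la_2<\cdots\to\infty$ with $\la_{k+1}-\la_k=O(\la_k^{-1/2-\ep})$ is exactly the spectrum of a Schr\"odinger operator $\Delta+V$ on $\R^3$ with a smooth potential. The exponent is sharp, since the Weyl law makes the statement false for $\ep=0$. In particular, $\{k^\alpha\}$ is the eigenvalue sequence of such an operator if and only if $\alpha<2/3$. More generally, every countable set which is bounded below and satisfies the same gap condition is a simple pure point spectrum.

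The proof uses a random lattice of point resonators, and a Minami-type estimate, to break the spectrum into small clusters. An iteration then moves all the eigenvalues onto the prescribed set, while the resonators are replaced, one at a time, by smooth wells which do not trap high frequencies.
\end{abstract}

\section{Introduction}

Weyl's theorem \cite{weyl} says that a bounded domain $X\subset\R^n$ has asymptotically $c_n|X|\la^{n/2}$ Dirichlet eigenvalues below $\la$. For a Schr\"odinger operator $\Delta+V$ on a noncompact space, the corresponding formula for the eigenvalue counting function is
\be\label{weyl}
\N(\la)\sim c_n\int(\la-V)_+^{n/2}\,dx,\qquad\la\to\infty.
\ee
Rozenbljum \cite{roz} proved it for a large class of potentials on $\R^n$. Dai and Yan \cite{DY} proved it on manifolds of bounded geometry, under a doubling condition and an oscillation condition. Braverman, Dai and Yan \cite{BDY} then gave a criterion which needs neither doubling nor bounded geometry. These works also contain potentials for which \eqref{weyl} fails. One consequence of Weyl's theorem does hold for every semibounded operator on $\R^n$ with smooth potential and discrete spectrum, namely
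\be\label{nec}
\N(\la)/\la^{n/2}\to\infty .
\ee

This leads to the converse question. Beyond \eqref{nec}, is there any law that the eigenvalues must obey? Which sequences occur as spectra?

On the line, the question can be studied through the Gel'fand--Levitan theory \cite{GL}. No such theory is available in higher dimensions. There, Colin de Verdi\`ere \cite{CdV} showed how to prescribe \emph{finitely many} eigenvalues; see \cite{Loh,Muk} for later developments. Hempel, Seco and Simon \cite{HSS} prescribed the essential spectrum of a Neumann Laplacian, and Behrndt and Khrabustovskyi \cite{BK2} prescribed the essential spectrum and part of the discrete spectrum of one-dimensional operators with $\delta$-interactions; see \cite{BK1} for a survey. Apart from separation of variables, we know of no method in the literature for prescribing an entire discrete spectrum by a smooth potential in dimension greater than one.

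In this paper we give such a method in dimension three. It works down to the exponent dictated by \eqref{nec}.

\subsection{Notations and Assumptions}

We write $\Delta=-\sum\partial_j^2$, and all potentials are real. If $V$ is smooth and $\Delta+V$ is bounded below on $C_c^\infty(\R^3)$, then it is essentially self-adjoint by the Povzner--Wienholtz theorem (see \cite{BMS}). We use the same symbol for its closure. We fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[\frac9{10},\infty)$. The notation $f\asymp g$ means $cg\le f\le Cg$.

\begin{defn}
A countable set $\Lambda\subset\R$ is \textbf{admissible} if it is bounded below and, for some $\ep>0$,
\be\label{gap}
\operatorname{dist}(\la,\Lambda)=O(\la^{-1/2-\ep})\quad\text{as }\la\to+\infty .
\ee
\end{defn}

No upper bound on the density of $\Lambda$, and no separation of its points, is assumed.

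\subsection{Main Results}

\begin{thm}\label{main}
Let $\Lambda$ be admissible. Then there exists $V\in C^\infty(\R^3)$ such that $\Delta+V$ is bounded below and $L^2(\R^3)$ has an orthonormal basis $\{u_\mu\}_{\mu\in\Lambda}$ with
\[(\Delta+V)u_\mu=\mu u_\mu .\]
\end{thm}

Combining this with \eqref{nec} (see Appendix \ref{sharp}), we obtain:

\begin{thm}[Converse to Weyl's law]\label{converse}
Let $\la_1<\la_2<\cdots\to\infty$ satisfy $\la_{k+1}-\la_k=O(\la_k^{-\beta})$. If $\beta>\frac12$, there exists $V\in C^\infty(\R^3)$ such that $\Delta+V$ has discrete spectrum and its $k$-th eigenvalue is $\la_k$ for every $k$. The statement is false for $\beta=\frac12$. For $\alpha>0$, the sequence $\la_k=k^\alpha$ occurs if and only if $\alpha<\frac23$.
\end{thm}

\begin{cor}
\begin{enumerate}[(1)]
\item If $F\in C^1(\R)$ and $F'(\la)\ge\la^{1/2+\ep}$ for large $\la$, then some smooth potential on $\R^3$ has $\N(\la)=F(\la)+O(1)$ as $\la\to\infty$.
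\item If $\Lambda$ is admissible and $\min\Lambda=0$, then $\Lambda$ is the simple pure point spectrum of the weighted Laplacian of a smooth probability measure $e^{-f}dx$ on $\R^3$.
\item Every closed set which is bounded below and satisfies \eqref{gap} is the spectrum of a Schr\"odinger operator on $\R^3$ with a smooth potential.
\end{enumerate}
\end{cor}

For (1), solve $F(\la_k)=k$ for large $k$. For (2), let $e^{-f}$ be the square of the positive ground state $u_0$. For (3), take a countable dense subset.

\subsection{Main ideas and outline of the proof}

A first attempt would use one distant well for each prescribed eigenvalue. This puts $\Lambda$ into the spectrum, but it does not keep other points out. Once $V$ has been fixed on a ball, that ball contributes about $\la^{3/2}$ eigenvalues below $\la$, for all large $\la$. Each of them has to be moved exactly onto $\Lambda$ by changing $V$ elsewhere. When $\ep$ is small there is little room for this, so the unwanted eigenvalues must not form large clusters. Moreover, whatever is added to $V$ to control one range of energies disturbs all the higher ones.

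We first work with an idealized object, the \emph{point resonator}: one extra quantum state, coupled to $\R^3$ at one point. The proof has three parts.
\begin{enumerate}[(1)]
\item A resonator is a limit of smooth wells, and these wells do not trap waves of high frequency, uniformly in their size (\S\ref{res}).
\item We place a lattice of resonators with random energies in a confining potential. Every eigenvector then has substantial weight on the resonators. It follows that, slightly below the scale of the mean spacing, clusters near $\la$ have at most $\log\log\la$ elements. This remains true after finitely many resonators have been replaced by wells (\S\ref{random}).
\item Attaching two more resonators to a cluster removes one of its elements and creates three isolated eigenvalues, which are controlled by three parameters. We move these onto $\Lambda$, and repeat at finer and finer resolution (\S\ref{lock}).
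\end{enumerate}

Point resonators are a case of Pavlov's point interactions with internal structure \cite{Pav}; see \cite{AGHH} for the approximation of ordinary point interactions by potentials. The cluster bound adapts the proof by Combes, Germinet and Klein \cite{CGK} of Minami's estimate \cite{Min}. The idea of keeping eigenvalues exact during an approximation, by controlling them through a submersion, is due to Colin de Verdi\`ere \cite{CdV}.

\subsection{Outlook}

Our results do not classify all spectra. We do not treat multiple eigenvalues, sequences with occasional large gaps, or the borderline condition $\la_{k+1}-\la_k=o(\la_k^{-1/2})$. The potential is in general unbounded below, and Appendix \ref{sharp} shows that this cannot be avoided. In dimension $n$ we expect the critical exponent to be $\frac n2-1$. Point resonators do not exist for $n\ge4$, so that case needs a further idea.

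\section{Point Resonators and Smooth Wells}\label{res}

After adding a constant and decreasing $\ep$, we \textbf{assume from now on that} $\Lambda\subset[1,\infty)$ and $\ep<\frac1{10}$.

\subsection{Systems of resonators}

A \emph{system} consists of a smooth potential $V$, a countable set of \emph{resonators}, and a real symmetric matrix $M$ indexed by them, whose graph is a disjoint union of finite rooted trees. Each root $i$ has a coupling $g_i\in\R$ and a position $x_i\in\R^3$. These positions are distinct and form a locally finite set. Any other resonator has coupling $0$ and the position of its root.

For each root choose a radius $\rho_i$, and set
\[
G_i(x)=\frac{\chi(|x-x_i|/\rho_i)}{4\pi|x-x_i|},\qquad \Delta G_i=\delta_{x_i}-b_i .
\]
Then $b_i$ is smooth, $|b_i|\le C\rho_i^{-3}$ and $\int b_i=1$. For $\Psi=(u,a)\in L^2(\R^3)\oplus\ell^2$, write
\[\phi=u+\Gamma a,\qquad \Gamma a=\sum g_ia_iG_i.\]
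The quadratic form of the system is
\be\label{form}
\begin{aligned}
q(\Psi)={}&\|\nabla\phi\|^2+\int Vu^2+\ip{Ma}{a}+2\sum_ig_ia_i\ip{b_i}{\phi}\\
&-\sum_{i,j}g_ig_ja_ia_j\big(\ip{G_i}{b_j}+1_{i\ne j}G_j(x_i)\big),
\end{aligned}
\ee
where the sums run over roots. It will be closed and bounded below in all our examples. On the domain of the associated operator, $\phi\in H^2_{\rm loc}$ and
\be\label{oper}
H\Psi=\Big(\Delta\phi+Vu+\sum g_ia_ib_i,\ \ Ma+\big(g_iu^{\rm reg}(x_i)\big)_i\Big),
\ee
where $u^{\rm reg}(x_i)=\phi(x_i)-\sum_{j\neq i}g_ja_jG_j(x_i)$. The first component is just $(\Delta+V)u$ away from the roots, and
$u=-g_ia_i/(4\pi|x-x_i|)+u^{\rm reg}(x_i)+o(1)$ near $x_i$. In particular, finitely many radii may be changed without changing $H$. We denote by $e_i$ the standard basis of $\ell^2$, and attach to $\Psi$ the measure
\[\mathfrak m_\Psi=u^2dx+\sum_i a_i^2\delta_{x_i}.\]

Our starting point is the \emph{lattice system}. Its potential is $V_0=L\cosh|x|$, with $L$ large. Subdivide the unit cubes of $\R^3$ into cubes $Q_i$ with centers $x_i$ and sides
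\[h_i\asymp s_i^{-1/2}(\log s_i)^{-4},\qquad s_i:=V_0(x_i).\]
Put one resonator at each $x_i$, with $\rho_i=h_i/2$, $g_i=(\log s_i)^{-14}$ and $M_{ii}=\omega_i$. The $\omega_i$ are independent, and $\omega_i$ is uniformly distributed on $[s_i/4,\ s_i\log^3s_i]$. Since $\|b_i\|\le Ch_i^{-3/2}$ and $\|G_i\|\le Ch_i^{1/2}$,
\be\label{latform}
\Big|q(\Psi)-\|\nabla\phi\|^2-\int V_0\phi^2-\sum\omega_ia_i^2\Big|\le C\sum s_i^{4/5}\big(a_i^2+\|\phi\|^2_{L^2(Q_i)}\big).
\ee
Hence, for large $L$, the form is closed, $H$ has compact resolvent, and $H\ge L/8$.

\subsection{Replacing resonators by wells}

For $m>0$, $0<\delta<\frac14$ and $r=|x|$, set
\[
\psi=r^{\chi(r/\delta)-1}\Big(\frac{\sqrt m\,\delta}{\pi(r^2+\delta^4)}\Big)^{\chi(r/\delta)},\qquad U=U_{\delta,m}=-\frac{\Delta\psi}{\psi},\qquad \varrho=r^2\psi^2 .
\]
Then $\psi$ is smooth and positive. For $r\ge\delta$ we have $\psi=1/r$, $U=0$ and $\varrho=1$. Uniformly for $m$ in compact sets,
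\be\label{well}
|\nabla\psi|\le\frac{C\psi}r,\qquad|U|\le \frac C{r^2},\qquad \varrho\asymp\Big(\frac{\delta r}{r^2+\delta^4}\Big)^2\ \text{ for }r\le\delta ,
\ee
and the integrals of $\psi^2$ over $B_{\delta/2}$ and over $B_\delta$ both tend to $m$ as $\delta\to0$. Also
\be\label{gs}
\|\nabla(\psi v)\|^2+\int U\psi^2v^2=\int\psi^2|\nabla v|^2 .
\ee

We modify the lattice system by the four operations below. The resonators which have been grafted or inserted form the \emph{head}, and the remaining ones are \emph{untouched}. The last three operations depend on a large integer $N$, their \emph{index}.
\begin{itemize}
\item \textbf{Grafting.} Make an untouched resonator the root of a finite tree. The entries of $M$ on this tree become free parameters, with the edge entries nonzero.
\item \textbf{Inserting.} Add a one-vertex tree at an unoccupied rational point, with coupling $1/N$. Its diagonal entry is a free parameter.
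\item \textbf{Detaching.} Let $j$ be a neighbor of a root $i$ in the head. Delete the edge $ij$, and make $j$ a root at $x_i+(1/N,0,0)$ with coupling $g_j=-4\pi M_{ij}/(Ng_i)$.
\item \textbf{Smoothing.} Delete a root $i$ of the head which has no neighbors, and add to $V$ the function
\[U_{1/N,\,m}(x-x_i)+\big(M_{ii}-V(x_i)\big)\chi(N|x-x_i|),\qquad m=(4\pi/g_i)^2.\]
\end{itemize}
Index $N=\infty$ refers to the system before the operation; for inserting, it includes the new resonator with coupling $0$.

A finite sequence of operations is a \emph{plan}. There are countably many plans. A plan and a value $\theta$ of its parameters determine a \emph{base system}. Let $\cP_n$ be the compact set of parameters whose entries have modulus at most $n$, and whose edge entries have modulus at least $1/n$. Parameters are always measured in the maximum norm.

A base system may be \emph{decorated} by extending the untouched resonators to trees, using finitely many new resonators with diagonal entries at least $1$. We require that the off-diagonal part $T$ of $M$ outside the head satisfy
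\be\label{deco}
|\ip{Ta}{a}|\le\tfrac12\Omega(a),\qquad \Omega(a):=\sum_{i\notin\text{head}}M_{ii}a_i^2 .
\ee

A constant is called \textbf{uniform} if it depends only on $\ep$, $L$, $n$ and the plan, and \emph{not on the index of the last operation}, provided this index is large. For the empty plan, uniform constants are also independent of $L$.

\begin{lem}\label{basic}
There is a uniform constant $B$ such that every decorated system with parameter $\theta_0\in\cP_n$ has the following properties.
\begin{enumerate}[(1)]
\item $H$ has compact resolvent, and $\|\Psi\|^2+\Omega(a)\le Bq^+(\Psi)$, where $q^+=q+B\|\cdot\|^2$.
\item For complex $|\theta-\theta_0|\le1/(2B)$ there are operators $Z_\theta$ which preserve the component $a$, and forms $q_\theta$, both holomorphic in $\theta$, with
\[\|Z_\theta-1\|\le B|\theta-\theta_0|,\qquad|q_\theta-q|\le B|\theta-\theta_0|\,q^+ .\]
For real $\theta$, $q_\theta$ is the pullback by $Z_\theta$ of the form with parameter $\theta$. Neither $Z_\theta$ nor $q_\theta-q$ involves the decoration.
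\item Let the last index $N$ tend to $\infty$, with everything else fixed. Then the $k$-th eigenvalue converges to that for $N=\infty$. If the latter is simple, the unit eigenvectors, with suitable signs, converge in the following sense: $\mathfrak m_\Psi$ converges weakly, and $u$ converges in $L^2$ outside any neighborhood of the point where the operation takes place.
\end{enumerate}
\end{lem}

\begin{proof}
If the last operation is a smoothing, let $\psi$ and $U$ belong to its well, which we call the \emph{last well}. Otherwise put $\psi=1$ and $U=0$. Then
\be\label{VW}
V=V_0+W+U,\qquad W\text{ uniformly bounded, with uniformly bounded support.}
\ee
Shrink finitely many radii, independently of $N$, so that the balls $B_{\rho_i}(x_i)$ are disjoint and avoid the last well. The only exception is the pair $i,j$ of a last detaching. For this pair we use equal radii, and then $g_ig_jG_j(x_i)=-M_{ij}$. Thus all coefficients of \eqref{form} coming from the head are uniformly bounded. Writing $\phi=\psi v$, we get from \eqref{latform}, \eqref{gs} and \eqref{deco} that, for large $B$,
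\[q^+(\Psi)\asymp\int\psi^2\big(|\nabla v|^2+V_0v^2\big)+\Omega(a)+\|a\|^2 .\]
This gives (1). For (2), let $Z_\theta$ be the map which keeps $(v,a)$ fixed. In these variables the parameters enter only through $W$, through the finitely many bounded coefficients, and through the factor $m^{\chi/2}$ in $\psi$. All of these are holomorphic with uniform bounds.

For inserting and detaching, the form and the norm converge relative to $q^+$ in the variables $(\phi,a)$, which gives (3).

Consider a smoothing at $x_i=0$, and put $\delta=1/N$. For $N=\infty$, write $\phi-g_ia_iG_i=v/r$. The spherical mean $\bar v$ satisfies $a_i^2=m\bar v(0)^2$. As $4\pi rb_i=\partial_r^2\,\chi(r/\rho_i)$, integration by parts gives
\[\|\nabla\phi\|^2+2g_ia_i\ip{b_i}{\phi}-g_i^2a_i^2\ip{G_i}{b_i}=\int r^{-2}|\nabla v|^2 .\]
Thus both systems are described near $0$ by a function $v$ and a weighted Dirichlet form $\mathcal D(v)$. The norm is given by the weight $\psi^2dx$ for finite $N$, and by $r^{-2}dx+m\delta_0$ for $N=\infty$. Define
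\[v^\flat=\bar v(\max\{r,\delta\})+\zeta(r)(v-\bar v),\]
where $\zeta=0$ for $r\le\delta$, $\zeta=1$ for $r\ge\sqrt\delta$, and $\zeta$ is affine in $\log r$ in between.

By the Poincar\'e inequality on spheres, the weighted integral of $(v-\bar v)^2/r^2$ is at most $\mathcal D(v)/2$. By \eqref{well}, $\int_0^\delta\varrho(r)\int_r^\delta\varrho(s)^{-1}ds\,dr\le C\delta$. Hence, in either system,
\[\|v-v^\flat\|^2\le C\delta\,\mathcal D(v),\qquad\mathcal D(v^\flat)\le(1+o(1))\mathcal D(v).\]
On functions which are constant in $B_\delta$, the two Dirichlet forms coincide. The two norms, and the two potential terms, differ there by $o(1)q^+$, because $B_\delta$ has mass $m+o(1)$ and the average of $V_0+W$ over it is $M_{ii}+o(1)$.

So $v\mapsto v^\flat$ maps each form domain to the other. Up to errors $o(1)q^+$, it preserves the squared norm and does not increase the form. By the min-max principle the eigenvalues converge. Moreover, when the $k$-th limit eigenvalue is followed by a gap, the span of the first $k$ eigenvectors is mapped close to the corresponding span. This proves (3).
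\end{proof}

\subsection{The wells do not trap}

It is important that the next lemma assumes \textbf{no relation} between the frequency and the size of the well.

\begin{lem}\label{notrap}
Consider a sequence of wells $U=U_{\delta,m}$ with $m$ in a compact set, of frequencies $\tau\to\infty$, and of functions $\phi$ with
\[\|\phi\|_{L^2(B_1)}\le1,\qquad\|(\Delta+U-\tau^2)\phi\|_{L^2(B_1)}=o(\tau^2).\]
Then for each $R>1$, $\ \|\phi\|_{L^2(B_{R/\tau})}+\tau^{-1}\|\nabla\phi\|_{L^2(B_{R/\tau}\setminus B_{1/(R\tau)})}\to0$.
\end{lem}

\begin{proof}
By a unitary dilation we may take $\tau=1$, on balls exhausting $\R^3$. Along a subsequence, $\phi$ converges in $H^1_{\rm loc}(\R^3\setminus0)$ to an $L^2$ solution of $(\Delta+U_\infty-1)\phi_\infty=0$, where $U_\infty$ is radial and $O(r^{-2})$. Each spherical harmonic coefficient $y$ of $r\phi_\infty$ solves $-y''+O(r^{-2})y=y$, so $y,y'\in L^2(1,\infty)$. But $y^2+y'^2$ has a positive limit unless $y=0$. Hence $\phi\to0$ in $H^1_{\rm loc}(\R^3\setminus0)$.

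It remains to treat a small ball. Let $\zeta=\chi(r/c)$, with $c<1$ small and fixed. If $\phi$ has spherical mean zero, then by \eqref{gs} and the Poincar\'e inequality on spheres,
\[\|\zeta\phi\|^2\le\ip{(\Delta+U-1)\zeta\phi}{\zeta\phi}=\ip{(\Delta+U-1)\phi}{\zeta^2\phi}+\|\zeta'\phi\|^2\to0 .\]
If $\phi=\psi v$ is radial, write $(\Delta+U-1)\phi=\psi f$ and $F=\varrho v'$. Then $F(0)=0$ and $F'=-\varrho(v+f)$. Multiplying $v'=F/\varrho$ by $\zeta^2F$ and integrating by parts gives
\be\label{flux}
\int\frac{((\zeta F)')^2}{\varrho}\,dr=\int\frac{(\zeta F)^2+(\zeta'F)^2}{\varrho}\,dr-\int f\,(\zeta^2F)'\,dr .
\ee
By \eqref{well}, $\varrho$ is comparable to a function which is first nondecreasing and then nonincreasing. Express $\zeta F$ as an integral from $0$ in the first range, and from $c$ in the second. This gives
$\int(\zeta F)^2/\varrho\le Cc^2\int((\zeta F)')^2/\varrho$. For small $c$ this term can be absorbed in \eqref{flux}. Since $\int\varrho f^2\to0$ and $\int(\zeta'F)^2/\varrho\to0$, we obtain $\int_0^{c/2}\varrho(v+f)^2\to0$. Hence $\phi\to0$ in $L^2(B_{c/2})$.
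\end{proof}

\section{Eigenvalue Clusters of the Random Lattice}\label{random}

In this section $H$ is an undecorated base system with parameter in $\cP_n$. All constants are uniform, and $\la$ exceeds a uniform threshold. Let $H_0=\Delta+V$ on $L^2(\R^3)$. By \eqref{gs} and \eqref{VW}, $H_0\ge V_0-C$. Set
\[
\tau=\sqrt\la,\quad\ell=\log\la,\quad\gamma=\tau\ell^{-2},\quad w(x)=|x-\la|+\gamma,\quad\Pi=1_{[\la-\gamma,\la+\gamma]}(H_0).
\]

We will use the matrix Chernoff inequalities \cite[Theorem 1.1]{Tropp}. Let $X_i$ be independent operators on a space of dimension $D$, with $0\le X_i\le b$ and $\mu_-\le\sum\EE X_i\le\mu_+$. Then
\be\label{chernoff}
\PP\Big(\sum X_i\not\ge\frac{\mu_-}2\Big)\le De^{-\mu_-/(8b)},\qquad
\PP\Big(\Big\|\sum X_i\Big\|\ge t\Big)\le D2^{-t/b}\quad(t\ge2e\mu_+).
\ee

\subsection{Two estimates without resonators}

\begin{lem}\label{field}
\begin{enumerate}[(1)]
\item If $|\mu|\le2\la$, $V_0(x)\le20\la$, and $x$ stays a fixed distance from the last well, then
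$|\phi(x)|\le C\big(\tau\|\phi\|+\|(H_0-\mu)\phi\|\big)$.
\item Let $\Sigma=\{\la\ell^{-2}\le V_0\le2\la\}$. Then $\int_\Sigma\phi^2\ge c\ell^{-1}\|\phi\|^2$ for $\phi\in\Ran\Pi$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $z$ be $\phi$ times a fixed cutoff around $x$, and let $F=(\Delta+V_0-\mu)z$. By Caccioppoli's inequality, $\|F\|$ and $\|\nabla z\|$ are bounded by the right-hand side of (1). In polar coordinates centered at $x$, Morawetz's multiplier \cite{Mor} gives
\[\ip{F}{\partial_rz+z/r}=2\pi z(x)^2+\int\frac{|\nabla z|^2-(\partial_rz)^2}{r}-\frac12\int(\partial_rV_0)z^2 .\]
Now use Hardy's inequality and $|\nabla V_0|\le V_0\le C\la$.

(2) Let $\|\phi\|=1$. Let $\zeta$ be a fixed smooth function of $V_0/\la$, equal to $0$ for $V_0\le\frac54\la$ and to $1$ for $V_0\ge\frac32\la$. Then $|\nabla\zeta|\le C$. Pairing $(H_0-\la)\phi$ with $\zeta^2\phi$ gives
\be\label{agmon}
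\|\nabla(\zeta\phi)\|+\tau\|\zeta\phi\|\le C .
\ee
Let $x_0$ be the center of the last well, and $X=x-x_0$. Define $z$ by multiplying $\phi$ by $1-\chi(\tau|X|)$, and by a fixed smooth function of $V_0/\la$ which is $1$ for $V_0\le\frac32\la$ and $0$ for $V_0\ge2\la$. If there is no last well, take $x_0=0$ and omit the first factor. By \eqref{agmon} and Lemma \ref{notrap}, $\|z\|=1-o(1)$ as $\la\to\infty$.

We claim that $F=(\Delta+V_0-\la)z$ satisfies
\be\label{Fest}
\|F\|=o(\la),\qquad\||X|F\|=o(\tau).
\ee
Indeed, $|X|\le C\ell$ on the support of $z$. The contributions to $\|F\|$ of $(H_0-\la)\phi$, of $Wz$, and of the outer cutoff are $O(\gamma)$. The inner cutoff contributes $o(\la)$ by Lemma \ref{notrap}, and only where $|X|\le1/\tau$. Finally $|Uz|\le C|z|/|X|^2$, where $|X|\ge 1/(2\tau)$, and for every $R$,
\[\|z/|X|\|\le2\tau\|\phi\|_{L^2(B_{R/\tau}(x_0))}+\tau/R .\]
So $\|z/|X|\|=o(\tau)$ by Lemma \ref{notrap}, and \eqref{Fest} follows.

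In particular $\|\nabla z\|\le C\tau$, and the virial identity gives
\[\int\big(2\la-2V_0-X\cdot\nabla V_0\big)z^2=\ip{F}{2X\cdot\nabla z+z}=o(\la).\]
Thus $C\ell\int V_0z^2\ge\la$. The region $V_0\le\la\ell^{-2}$ contributes only $O(\la/\ell)$ to the left-hand side, and (2) follows.
\end{proof}

\subsection{Eigenvectors have weight on the resonators}

Let $P$ be the projection onto the untouched resonators with $|\omega_i-\la|\le\gamma$.

\begin{prop}\label{weight}
Fix the parameter and $\la$. With probability at least $1-e^{-\ell^2}$, every $\Psi=(u,a)$ in the domain of $H$ satisfies
\be\label{obs}
\|\Psi\|\le\ell^{17}\big(\|Pa\|+\tau^{-1}\|(H-\la)\Psi\|\big).
\ee
\end{prop}

\begin{proof}
\emph{Step 1: a regular form of the equations.} Use the radii $\rho_i=\min\{h_i/2,1/\tau\}$ for untouched roots and $\rho_i=1/\tau$ in the head. Put
\[\beta_i=b_i-(V-\la)G_i,\qquad \mathsf Ra=\sum g_ia_i\beta_i .\]
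Then $(H_0-\la)G_i=\delta_{x_i}-\beta_i$ and $|\beta_i|\le C\rho_i^{-3}$. Let $(H-\la)\Psi=(f,k)$. Substituting $\phi(x_i)=\ip{\beta_i}{\phi}+\ip{G_i}{(H_0-\la)\phi}$ in \eqref{oper}, we obtain
\be\label{eqs}
(H_0-\la)\phi+\mathsf Ra=f,\qquad(M-D-\la)a+\mathsf R^*\phi=k-\Gamma^*f,
\ee
where $D_{ij}=g_ig_j(\ip{G_i}{\beta_j}+1_{i\ne j}G_j(x_i))$. The matrix $D$ is the direct sum of a block of norm $O(\tau)$ on the head, and a diagonal matrix with $|D_{ii}|\le Cg_i^2/\rho_i$. Let $\mathsf w=\operatorname{diag}(w(M_{ii}))$. Then $M-D$ differs from $\operatorname{diag}(M_{ii})$ by $o(1)\mathsf w$ in the sense of forms.

\emph{Step 2: an upper bound for the coupling.} Put $g=\ell^{-14}$. We claim that, except with probability $\la^2e^{-c\ell^3}$,
\be\label{upper}
\sigma:=\|w(H_0)^{-1/2}\,\mathsf R\,\mathsf w^{-1/2}\|\le g\ell^9 .
\ee
The number $\sigma^2$ is the norm of $\sum g_i^2w(M_{ii})^{-1}y_i\otimes y_i$, where $y_i=w(H_0)^{-1/2}\beta_i$. Suppose that $i$ is in the head or $s_i\le10\la$. By Lemma \ref{field}(1), $\|1_I(H_0)\beta_i\|^2\le C\la$ for each interval $I\subset[-\la,2\la]$ of length at most $\tau$. Summing over such intervals,
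\[\|y_i\|^2\le C\la/\gamma+C\tau\ell+C\rho_i^{-3}/\la\le C\tau\ell^{12}.\]
We split the roots into three classes.
\begin{itemize}
\item The head, and the roots with $s_i\le\la^{1/10}$. There are at most $\la^{1/6}$ of them, and $w(M_{ii})\ge\la/2$. They contribute at most $\la^{-1/4}$.
\item The roots with $s_i>10\la$. Here $g_i^2\|\beta_i\|^2/w(\omega_i)\le Cg^2\ell^{12}s_i^{1/2}$. The $\beta_i$ have disjoint supports, and $V_0^{1/2}\le\tau+V_0/\tau\le C\ell^2w(H_0)$. So these roots contribute at most $Cg^2\ell^{14}$.
\item The remaining roots, of which there are fewer than $\la^2$. Their terms are independent, with norms at most $Cg^2\ell^{14}$. We have $\EE\,w(\omega_i)^{-1}\le C\ell/\la$ and $\|\beta_i\|^2\le C\tau^3\ell^{12}$. By disjointness of supports, the expected sum is at most $Cg^2\ell^{15}$.
\end{itemize}
Applying \eqref{chernoff} to the last class, with $t=g^2\ell^{17}$, proves \eqref{upper}.

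\emph{Step 3: a lower bound for the coupling.} Consider the cubes $Q_i$ which meet $\Sigma$. They have $h_i\le h:=C\tau^{-1}\ell^{-3}$ and $\int\beta_i=1+o(1)$. Poincar\'e's inequality gives
\[\|\phi\|^2_{L^2(Q_i)}\le Ch^3\ip{\beta_i}{\phi}^2+Ch^2\|\nabla\phi\|^2_{L^2(Q_i)} .\]
For $\phi\in\Ran\Pi$, the gradient terms add up to at most $C\ell^{-6}\|\phi\|^2$. So Lemma \ref{field}(2) gives $\sum\ip{\beta_i}{\phi}^2\ge c\tau^3\ell^8\|\phi\|^2$. Each of these resonators has $|\omega_i-\la|\le\gamma$ with probability at least $c\tau^{-1}\ell^{-5}$. Hence, on $\Ran\Pi$, the sum
\[\sum1_{|\omega_i-\la|\le\gamma}\ g_i^2\ \Pi\beta_i\otimes\Pi\beta_i\]
has expectation at least $cg^2\la\ell^3$. In particular $\dim\Ran\Pi\le\la^2$. Each term has norm at most $Cg^2\la$. By \eqref{chernoff}, except with probability $\la^2e^{-c\ell^3}$,
\be\label{lower}
\|P\mathsf R^*\phi\|\ge g\tau\|\phi\|\qquad(\phi\in\Ran\Pi).
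\ee

\emph{Step 4: conclusion.} Set
\begin{gather*}
X_0=\|w(H_0)^{1/2}\Pi\phi\|,\qquad X_1=\|w(H_0)^{1/2}(1-\Pi)\phi\|,\qquad Y=\|\mathsf w^{1/2}a\|,\\
\mathcal E=\gamma^{1/2}\|Pa\|+\gamma^{-1/2}\|(H-\la)\Psi\| .
\end{gather*}
Since $|x-\la|\ge w(x)/2$ whenever $|x-\la|\ge\gamma$, the equations \eqref{eqs} give
\[X_1\le2\sigma Y+C\mathcal E,\qquad Y\le3\sigma(X_0+X_1)+C\mathcal E .\]
Hence $X_1\le C\sigma^2X_0+C\mathcal E$. Now apply $\mathsf w^{-1/2}P$ to the second equation in \eqref{eqs}, and use \eqref{lower}:
\[gX_0\le\|\mathsf w^{-1/2}P\mathsf R^*\Pi\phi\|\le\sigma X_1+C\mathcal E\le C\sigma^3X_0+C\mathcal E .\]
As $\sigma^3\le g/\ell$, we conclude that $X_0+X_1+Y\le C\mathcal E/g$. Finally $\|\Psi\|\le C\gamma^{-1/2}(X_0+X_1+Y)$, which gives \eqref{obs}.
\end{proof}

\subsection{A Minami-type estimate}

\begin{defn}
A base system is \textbf{good above} $\la_*$ if the following hold for all $\la\ge\la_*$.
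\begin{itemize}
\item[(G1)] The estimate \eqref{obs} holds with $\ell^{18}$ in place of $\ell^{17}$, and with $P$ replaced by the projection onto the untouched resonators with $\omega_i\in[\la/2,2\la]$.
\item[(G2)] At most $\log\log\la$ eigenvalues, counted with multiplicity, lie within $\la^{-1/2-\ep/4}$ of $\la$.
\end{itemize}
\end{defn}

\begin{prop}\label{good}
With probability at least $1-C/\la_*$, where $C$ is uniform, the base system is good above $\la_*$ for all parameters in $\cP_n$ simultaneously.
\end{prop}

\begin{proof}
First fix the parameter and $\la$. Let $I$ be the interval with center $\la$ and radius $2\la^{-1/2-\ep/4}$, and let $\mathsf n$ be the number of eigenvalues in $I$. Let $\mathcal I$ be the set of untouched $i$ for which $|\omega_i-\la|\le\gamma$ is possible. It has at most $C\la^{3/2}\ell^{15}$ elements, and the corresponding $\omega_i$ have densities at most $C/\la$. If \eqref{obs} holds and $\mathsf n\ge1$, then
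\[1\le4\ell^{34}\sum_{i\in\mathcal I}\ip{1_I(H)e_i}{e_i}.\]

We now argue as in \cite{CGK}. Let $\mathsf n_i$ be the count after $\omega_i$ has been replaced by an independent copy. This is a rank one perturbation, so $\mathsf n\ge k$ implies $\mathsf n_i\ge k-1$. The latter event is independent of $\omega_i$. Moreover $\int\ip{1_I(H)e_i}{e_i}\,d\omega_i\le|I|$ by spectral averaging \cite{SW}. Therefore, for $k\ge1$,
\[\PP(\mathsf n\ge k)\le e^{-\ell^2}+C\ell^{49}\la^{1/2}|I|\,\PP(\mathsf n\ge k-1)\le e^{-\ell^2}+\la^{-\ep/5}\,\PP(\mathsf n\ge k-1).\]
Iterating, we see that the probability that \eqref{obs} fails, or that $\mathsf n\ge\log\ell-1$, decays faster than any power of $\la$.

For $\la\in[2^j,2^{j+1}]$, take a net of mesh $2^{-4j}$ in $(\theta,\la)$. Its size is polynomial in $2^j$. So both conclusions hold at all its points, except with probability $C2^{-j}$. By Lemma \ref{basic}(2), $(H_\theta+2B)^{-1}$ is uniformly Lipschitz in $\theta$. This gives (G2) at all points. For (G1), let $\theta'$ be a nearby point of the net, and apply \eqref{obs} there to $\Psi'=(H_{\theta'}+2B)^{-1}(H_\theta+2B)\Psi$. It suffices to note that
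\begin{gather*}
\|\Psi'-\Psi\|\le C\la^{-4}\|(H_\theta+2B)\Psi\|,\\
(H_{\theta'}-\la)\Psi'=(H_\theta-\la)\Psi+(\la+2B)(\Psi-\Psi').\qedhere
\end{gather*}
\end{proof}

\begin{cor}\label{omega}
For every large $L$, the $\omega_i$ can be fixed so that:
\begin{enumerate}[(1)]
\item The lattice system is good above $(L/8)^{1/2}$.
\item For every plan and every $n$ there is $\la_*$ such that the base system is good above $\la_*$ for all parameters in $\cP_n$. If the last operation has an index, this is meant for infinitely many values of that index, with the same $\la_*$.
\end{enumerate}
\end{cor}

\begin{proof}
Property (1) has probability at least $\frac12$. By Fatou's lemma, the event in Proposition \ref{good} occurs for infinitely many indices with probability at least $1-C/\la_*$. Since there are countably many plans, (2) holds almost surely.
\end{proof}

\section{Moving the Eigenvalues onto $\Lambda$}\label{lock}

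\subsection{The induction}

The construction runs in discrete time $\nu\ge\nu_0$, where $\nu_0$ is large in terms of $\Lambda$ and $\ep$. Define the scales
\[
d_\nu=e^{-\nu^3}=L_\nu^{-3/2-\ep/2},\qquad\eta_\nu=(d_{\nu+1}/d_\nu)^{1/5},\qquad r_\nu=\eta_\nu^3d_\nu .
\]
Thus $L_\nu\to\infty$ and $d_{\nu+1}=\eta_\nu^2r_\nu$. The letter $K$ denotes any quantity bounded by $\nu^{C\nu}$, with $C$ independent of the plan. Since $\eta_\nu\le e^{-3\nu^2/5}$, the product $K\eta_\nu$ tends to $0$ faster than exponentially. We take $L=8L_{\nu_0}$, and fix the $\omega_i$ by Corollary \ref{omega}.

In this section the \emph{distance} between $\mu,\mu'>0$ is $|\log(\mu/\mu')|$. A \emph{cluster} at time $\nu$ is a maximal string of consecutive eigenvalues, with multiplicity, whose successive distances are at most $d_\nu$.

A \emph{box} of energy $E$, made at time $\nu$, is a pair of resonators with matrix
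\[E\left(1+r_\nu\begin{pmatrix}0&1\\1&1\end{pmatrix}+\Theta\right),\qquad\Theta\text{ a symmetric $2\times2$ matrix}.\]
Its first resonator is joined to one earlier resonator outside the head. An inserted resonator will have diagonal entry $\mu(1+\vartheta)$ with $\mu\in\Lambda$. The entries of all the $\Theta$, and all the $\vartheta$, are the \emph{controls}. They remain controls after their resonators have been grafted, detached or smoothed.

Each control starts at $0$ and changes by at most $K\eta_\nu d_{\nu+1}$ at time $\nu$. Hence $|\vartheta|\le\frac12$ forever, and $|\Theta|\le r_j/2$ for a box made at time $j$. For each plan that we use, we choose $n$ so that $\cP_n$ contains all these values. By Lemma \ref{basic}(1), after increasing the uniform constant $B$, Lemma \ref{basic}(2) holds with the vector of all controls as the variable $\theta$.

A \emph{state at time $\nu$} is a decorated system $H\ge1$, together with a set of \emph{locked} eigenvalues, as many as there are controls, such that:
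\begin{itemize}
\item[(S1)] Each locked eigenvalue lies in $\Lambda$ and is a cluster of size one.
\item[(S2)] The Jacobian $J$ of the logarithms of the locked eigenvalues with respect to the controls satisfies $\|J^{-1}\|_{\ell^\infty\to\ell^\infty}\le(\nu!)^3$.
\item[(S3)] $B\le\nu$, and the base system is good above $L_\nu^{1/2}$ throughout $\cP_n$.
\item[(S4)] Outside the head, the edges made at time $j<\nu$ form a matrix of norm at most $\eta_jL_j^{1/4-\ep/4}$. They join resonators with diagonal entries in $[L_j^{1/2},4L_j]$.
\end{itemize}
Condition (S4) implies \eqref{deco}, and also
\be\label{T}
\|T\|\le L_\nu^{1/4-\ep/4}.
\ee
The lattice system, with nothing locked, is a state at time $\nu_0$.

We record the perturbation theory that we need. Suppose $H\ge\frac12$ and $B\le\nu$. By min-max, a small change $\theta$ of the controls moves every eigenvalue a distance at most $C\nu^2|\theta|$. Let $\mu$ be a simple eigenvalue at distance at least $s\le1$ from the others, with unit eigenvector $\Psi$. Then
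\be\label{pert}
\partial\log\mu=\mu^{-1}\partial q_\theta(\Psi)-\partial\|Z_\theta\Psi\|^2,\qquad|\partial^2\log\mu|\le K/s,\qquad\|\partial\Psi\|\le K/s,
\ee
for derivatives in unit directions and changes $|\theta|\le s/K$. Indeed, on the circle $|z-\mu|=s\mu/4$ we have $\|(H+\mu)(H-z)^{-1}\|\le C/s$. So Lemma \ref{basic}(2) and a Neumann series continue the eigenvalue and its projection holomorphically to $|\theta|\le s/K$, and Cauchy's estimates apply.

\subsection{One step}

A cluster is \emph{active} at time $\nu$ if it is not locked and meets $(0,L_\nu]$.

\begin{prop}\label{step}
Suppose that a state at time $\nu$ satisfies
\be\label{hyp}
\begin{gathered}
\text{clusters meeting $(0,L_{\nu+3}]$ have at most $\nu$ elements,}\\
\text{and active clusters lie above $L_\nu^{1-\ep/10}$.}
\end{gathered}
\ee
By attaching boxes, and changing the controls by at most $K\eta_\nu d_{\nu+1}$, we obtain a state at time $\nu+1$ with the following properties.
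\begin{enumerate}[(1)]
\item The old locked eigenvalues stay locked, with the same values, and their unit eigenvectors move by at most $K\eta_\nu$. All other eigenvalues exceed $L_\nu^{1/2}$.
\item Each unlocked cluster meeting $(0,L_{\nu+1}]$ has a \emph{parent}. This is an unlocked cluster at time $\nu$ whose minimum is at most $e^{d_\nu}$ times that of the child. The parent has at least as many elements as the child, and strictly more if it was active.
\end{enumerate}
\end{prop}

\begin{proof}
Write $d,\eta,r$ for $d_\nu,\eta_\nu,r_\nu$. Let $c$ run over the active clusters of diameter at most $r\eta$, which we call \emph{tight}. There are at most $K/d$ of them. Let $E_c$ be the least element of $c$, and $\Pi_c$ its spectral projection. Each tight cluster will receive a box of energy $E_c$.

\emph{Step 1: the possible points of attachment.} Let $P_c$ project onto the resonators outside the head with diagonal entries in $[E_c/2,2E_c]$. All the $P_c$ together involve at most $K/d$ resonators: at most $KL_\nu^{3/2}$ from the lattice, and at most $\sum_{j<\nu}K/d_j$ from boxes. We claim that
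\be\label{Pc}
E_cP_c\le KH,\qquad\operatorname{Tr}(P_c\Pi_c)\ge1/K .
\ee
The first inequality follows from Lemma \ref{basic}(1). For the second, let $\Psi$ be a unit eigenvector with eigenvalue $E_c$. By \eqref{T} and \eqref{hyp}, $\|T\|\le E_c^{1/3}$. The component $\Psi^b$ in the base system $H^b$ satisfies $\|(H^b-E_c)\Psi^b\|\le\|T\|$. So (G1) gives $\|\Psi^b\|\le K\|P_c\Psi\|+o(1)$. On the decoration, the eigenvalue equation reads $(M_{ii}-E_c)a_i=-(Ta)_i$. So the part of $\Psi$ there which lies outside $\Ran P_c$ has norm at most $2\|T\|/E_c$. Hence $\|P_c\Psi\|\ge1/K$.

\emph{Step 2: choosing them.} Independently for each $c$, choose $e_i\in\Ran P_c$ with probability proportional to $\|\Pi_ce_i\|^2$. Put
\[
t_c=\frac{rE_c}{\|\Pi_ce_i\|}e_i,\qquad y_c=(E_cH)^{-1/2}t_c,\qquad m_E(x)=1+\frac1{|\log(x/E)|+d}.
\]
By \eqref{Pc}, $\EE\,t_c\otimes t_c\le Kr^2E_c^2P_c$. So $\EE\,y_c\otimes y_c$ has norm at most $Kr^2$ and rank at most $K/d$.

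Let $E\le L_{\nu+2}$ be the least element of a cluster. By \eqref{hyp}, the sum of $m_E$ over the eigenvalues within distance $1$ of $E$ is at most $K/d$. Elsewhere $m_E\le2$. Therefore
\[
\EE\ip{m_E(H)y_c}{y_c}\le Kr^2/d,\qquad\EE\|t_c\|^2\le Kr^2L_\nu^2/d,\qquad\sum_cm_E(E_c)\le K/d .
\]
Condition each choice on the event that $\ip{m_{E_c}(H)y_c}{y_c}$ and $\|t_c\|^2$ are at most four times these bounds. This event has probability at least $\frac12$, so expectations at most double. We have $m_E(E_c)m_E(x)\le4d^{-1}m_{E_c}(x)$, because one of $E_c$ and $x$ is at least half as far from $E$ as they are from each other.

It follows that in each of the sums
\be\label{choice}
\sum_cm_E(E_c)\ip{m_E(H)y_c}{y_c}\le\frac{Kr^2}{d^2},\qquad\sum_c\ip{t_c}{e_i}^2\le\frac{Kr^2L_\nu^2}{d},
\ee
both the individual terms and the expectation of the sum obey the stated bound. By the scalar case of \eqref{chernoff}, each sum exceeds $\nu^4$ times this bound with probability at most $2^{-\nu^4}$. There are at most $K/d$ values of $E$ and $i$. So we can fix a choice for which \eqref{choice} holds for all of them.

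Attach the box of $c$ by the term $t_c\otimes f_c+f_c\otimes t_c$, where $f_c$ is the basis vector of its first resonator. Call the new operator $H'$. The second bound in \eqref{choice} gives (S4).

\emph{Step 3: a model operator.} Write
\[H'=\Hm+Y,\qquad Y=\sum_c\big((1-\Pi_c)t_c\otimes f_c+f_c\otimes(1-\Pi_c)t_c\big).\]
The operator $\Hm$ is block diagonal. It agrees with $H$ on the clusters which are not tight. On the sum of $\Ran\Pi_c$ and the box of $c$,
\[
\Hm=E_c\big(1+r(A\oplus0)+O(r\eta)\big),\qquad A=\begin{pmatrix}0&1&0\\1&0&1\\0&1&1\end{pmatrix},
\]
where $A$ acts on the span of $\Pi_ct_c$ and the box. The eigenvalues $\xi_1,\xi_2,\xi_3$ of $A$ are distinct and nonzero. So $c$ is replaced by $|c|-1$ eigenvalues within distance $O(r\eta)$ of $E_c$, and three \emph{new} eigenvalues at distance at least $r/C$ from all others.

The box component $z_\alpha$ of the unit eigenvector of $A$ for $\xi_\alpha$ is a nonzero multiple of $(\xi_\alpha-1,1)$. These three vectors are pairwise independent, so
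\be\label{J0}
J_0:\Theta\longmapsto\big(\ip{\Theta z_\alpha}{z_\alpha}\big)_{\alpha=1,2,3}\quad\text{is invertible.}
\ee

\emph{Step 4: comparison with the model.} Fix any cluster of $H$ with least element $E\le L_{\nu+2}$. Let $Q$ project onto its block of $\Hm$, and let $w=|\Hm-E|+dE$. On the block of a tight cluster $c$, $w$ is within a factor $2$ of the scalar $|E_c-E|+dE$. Also $x/(|x-E|+dE)\le Cm_E(x)$. Estimating the Hilbert--Schmidt norm by \eqref{choice}, we get
\[\|w^{-1/2}Yw^{-1/2}\|\le\sigma:=K\eta^3 .\]
By \eqref{hyp}, $w\le C\nu dE$ on $\Ran Q$. On $\ker Q$ we have $|\Hm-z|\ge w/(C\nu)$, for every $z$ within distance $d/4$ of the interval spanned by the cluster. Since $QYQ=0$, the Cauchy--Schwarz inequality gives
\[\pm Y\le K\sigma^2dE\,Q+\nu^{-2}w\,(1-Q).\]
The right-hand side commutes with $\Hm$, and its second term cannot move the eigenvalues of other blocks to the cluster. By min-max, the eigenvalues of $H'$ with the indices of our block lie within distance
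\be\label{shift}
K\sigma^2d=K\eta\,d_{\nu+1}
\ee
of those of $\Hm$.

Let $z$ be one of them, with unit eigenvector $\Psi$. Projecting $(\Hm-z)\Psi=-Y\Psi$ by $1-Q$, and then by $Q$, we find
\[\|w^{1/2}(1-Q)\Psi\|\le K\sigma(dE)^{1/2},\qquad\|(\Hm-z)Q\Psi\|\le K\sigma^2dE .\]
Suppose that $z$ comes from an old locked eigenvalue or from a new one. Its model eigenvalue is isolated by $r/C$, and $\Hm+E\le2w/d$. So the model eigenvector $\Psi^{\rm mod}$ satisfies
\be\label{vec}
\big\|(1+\Hm/E)^{1/2}(\Psi-\Psi^{\rm mod})\big\|\le K\eta .
\ee

\emph{Step 5: tuning the controls.} Declare the new eigenvalues locked. Note that $H\oplus\bigoplus_cE_c\le2\Hm$. By \eqref{pert} and \eqref{vec}, the Jacobian for $H'$ is
\[\begin{pmatrix}J&0\\O(\nu^2)&\bigoplus_cJ_0\end{pmatrix}+O(K\eta)\]
as an operator on $\ell^\infty$. By \eqref{J0}, its inverse has norm at most $C\nu^2(\nu!)^3$.

Assign to each old locked eigenvalue its old value, and to each new one a nearest point of $\Lambda$. By \eqref{gap} and \eqref{hyp}, this point is at distance at most $L_\nu^{-3/2-3\ep/4}\le\eta d_{\nu+1}$. Together with \eqref{shift}, all the required displacements are at most $K\eta d_{\nu+1}$.

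By \eqref{pert}, the Jacobian varies by at most $K\eta$ on a ball of radius $K\eta d_{\nu+1}$. The contraction principle gives controls in such a ball for which every locked eigenvalue has exactly its assigned value. This change moves all eigenvalues by at most $K\eta d_{\nu+1}$, and the locked eigenvectors by at most $K\eta$. Thus (S1)--(S3) hold at time $\nu+1$, and so does (1).

Finally, eigenvalues which come from different clusters remain at distance at least $d/2$. A tight cluster has lost one unlocked element. An active cluster which is not tight contains a gap of at least $r\eta/\nu\gg d_{\nu+1}$, so it has split. This proves (2).
\end{proof}

We now show that the hypothesis of Proposition \ref{step} holds automatically.

\begin{lem}\label{auto}
Consider states at times $\nu_0,\dots,\nu$, starting from the lattice system, such that consecutive ones satisfy Proposition \ref{step}(2). Then \eqref{hyp} holds at time $\nu$.
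\end{lem}

\begin{proof}
Let $p_\nu=\lceil\log\log L_{\nu+3}\rceil=O(\log\nu)$. We show by induction that the clusters meeting $(0,L_{\nu+3}]$ have at most $p_\nu$ elements.

Let $\la\ge L_\nu/2$. By (S4), the block of $H$ on the decoration is at most $\la/2$. Let $k$ be its dimension. Taking the Schur complement, and using \eqref{T}, we compare the counting functions of $H$ and its base system:
\[\N_{H^b}\big(\la-C\la^{-1/2-\ep/2}\big)\le\N_H(\la)-k\le\N_{H^b}(\la)\qquad(\la\ge L_\nu/2).\]
For $\la\le L_{\nu+3}$ we have $2p_\nu d_\nu\la\le\la^{-1/2-\ep/3}$. So (G2) bounds the size of the clusters which meet $[L_\nu,L_{\nu+3}]$. A lower cluster is either locked or no larger than its parent. This completes the induction.

Let $\mu$ be the least element of an active cluster. All its ancestors have minimum at most $2\mu$. Suppose that $2\mu<L_{\nu-p_\nu}$. Since the lattice system is at least $L_{\nu_0}$, we have $\nu-p_\nu>\nu_0$. The ancestors at times $\nu-p_\nu,\dots,\nu-1$ were then all active. So the size has dropped $p_\nu$ times, from at most $p_\nu$, which is impossible. Hence $\mu\ge L_{\nu-p_\nu}/2>L_\nu^{1-\ep/10}$.
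\end{proof}

\subsection{Proof of Theorem \ref{main}}

By Lemma \ref{auto}, Proposition \ref{step} can be applied indefinitely. It remains to add the unused points of $\Lambda$, to remove the resonators, and to pass to the limit.

\emph{Performing one operation.} Suppose that we wish to extend the current plan by one operation. The constants $B$ and $\la_*$ of the extended plan, given by Lemma \ref{basic} and Corollary \ref{omega}, do not depend on its last index. We wait, applying Proposition \ref{step}, until $B\le\nu$ and $\la_*\le L_\nu^{1/2}$. Then we perform the operation at the end of a step.

Grafting does not change the operator. For the other operations, let $N\to\infty$ along the indices supplied by Corollary \ref{omega}. By Lemma \ref{basic}(3), the eigenvalues converge for each real value of the controls. The Jacobians converge as well, because the second derivatives in \eqref{pert} are bounded uniformly in $N$. Hence a change $o(1)$ of the controls restores the locked values exactly.

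The separations of eigenvalues and the bound on $J^{-1}$ in the proof of Proposition \ref{step} hold with room to spare. So for large $N$ we again have a state, and the conclusions about eigenvalues in Proposition \ref{step} persist. We also take $N$ so large that, for every locked eigenvector, $\mathfrak m_\Psi$ moves by at most $\eta_\nu$ in the bounded Lipschitz metric, and $u$ moves by at most $\eta_\nu$ in $L^2$ outside the unit ball around the operation.

\emph{The order of the operations.} Enumerate $\Lambda=\{\mu_1,\mu_2,\dots\}$, and enumerate the lattice resonators. For $j=1,2,\dots$ do the following, with at most one operation per step.
\begin{enumerate}[(a)]
\item Wait until $L_{\nu-1}^{1/2}>2\mu_j$. All eigenvalues below $2\mu_j$ are then locked, and further steps do not change them. If $\mu_j$ is not among them, wait until its distance from the spectrum exceeds $2d_\nu$. Insert a resonator with diagonal entry $\mu_j(1+\vartheta)$ outside $B_j$, and declare its eigenvalue locked. For $N=\infty$ this only adds a block $1$ to the Jacobian, so the preceding argument applies. Then smooth this resonator.
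\item Wait until the tree on the $j$-th lattice resonator has stopped growing. This happens because its largest diagonal entry at most triples in one step, whereas a tree which receives a box at time $\nu$ has an entry at least $L_\nu^{1/2}$. Graft the tree. Detach its edges, from the root outwards, keeping all positions within distance $1$ of the original one. Then smooth all its resonators.
\end{enumerate}

\emph{The limit.} Let $H_\nu$ and $V_\nu$ be the operator and the potential at time $\nu$. Each compact set is affected by finitely many operations, and eventually contains no resonator. The controls converge. Hence $V_\nu\to V$ in $C^\infty_{\rm loc}$ for some smooth $V$. For $f\in C_c^\infty$ and large $\nu$,
\be\label{test}
H_\nu(f,0)=\big((\Delta+V_\nu)f,0\big).
\ee
Thus $\Delta+V\ge1$ on $C_c^\infty$, and it is essentially self-adjoint.

Each $\mu\in\Lambda$ is locked from some time on. Let $\Psi_{\mu,\nu}=(u_{\mu,\nu},a_{\mu,\nu})$ be its unit eigenvector. For each $R$, for all large $\nu$, and for all $\mu$ locked at time $\nu$,
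\be\label{cauchy}
\|u_{\mu,\nu+1}-u_{\mu,\nu}\|_{L^2(B_R)}\le K\eta_\nu .
\ee
So $u_{\mu,\nu}\to u_\mu$ in $L^2_{\rm loc}$, and $(\Delta+V)u_\mu=\mu u_\mu$. The measures $\mathfrak m_{\Psi_{\mu,\nu}}$ form a Cauchy sequence in the bounded Lipschitz metric. They therefore converge to a probability measure, which must be $u_\mu^2dx$. Hence $u_\mu$ is a unit eigenfunction of the self-adjoint operator $\Delta+V$, and the family $\{u_\mu\}$ is orthonormal.

It remains to prove completeness. Let $f\in C_c^\infty$ and $E>1$. By \eqref{test}, $\|H_\nu(f,0)\|\le C_f$ for large $\nu$. Therefore
\[\sum_{\mu\le E}\ip{f}{u_{\mu,\nu}}^2\ge\|f\|^2-C_f^2/E^2,\]
where the sum runs over the eigenvalues of $H_\nu$. For large $\nu$ these are all locked. There are at most $C_E+\nu$ of them, since eventually only insertions add to them. By \eqref{cauchy}, replacing $u_{\mu,\nu}$ by $u_\mu$ changes the sum by $o(1)$. Letting $\nu\to\infty$, and then $E\to\infty$, we obtain $\sum_{\mu\in\Lambda}\ip{f}{u_\mu}^2=\|f\|^2$. So $\{u_\mu\}$ is an orthonormal basis.\qed

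\appendix
\section{On Sharpness}\label{sharp}

\subsection{The exponent}

Let $V$ be smooth, and let $\Delta+V$ be bounded below on $\R^n$, with discrete spectrum. For any cube $X$, the min-max principle shows that $\N(\la)$ is at least the number of Dirichlet eigenvalues of $X$ below $\la-\sup_XV$. Hence $\liminf\N(\la)/\la^{n/2}\ge c_n|X|$. Since $X$ is arbitrary, \eqref{nec} follows.

Now let $n=3$ and $\la_k=k^\alpha$. The counting function is asymptotic to $\la^{1/\alpha}$, and the gaps are comparable to $\la_k^{1-1/\alpha}$. For $\alpha<\frac23$, Theorem \ref{main} applies. For $\alpha\ge\frac23$, \eqref{nec} fails. The case $\alpha=\frac23$ has gaps $O(\la_k^{-1/2})$. This completes the proof of Theorem \ref{converse}.

\subsection{Lower bounds for the potential}

Suppose that $V\ge-C$ on $\R^3$ and that the spectrum is discrete. The trace inequality of Harrell and Stubbe \cite{HS} gives, for every $z$,
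\[
\sum_k(z-\la_k)_+^2\le\frac43\sum_k(z-\la_k)_+\|\nabla u_k\|^2\le\frac43\sum_k(z-\la_k)_+(\la_k+C),
\]
where the $u_k$ are the unit eigenfunctions. Let $\Lambda$ consist of the numbers $\sqrt k$, together with $j^3$ further points in $[j,j+1]$ for each $j=100^m$, $m\ge1$. This set is admissible. At $z=10j$, the left-hand side is at least $80j^5$ for large $j$, while the right-hand side is at most $13j^5$. Thus the potential in Theorem \ref{converse} cannot in general be chosen bounded below.

\begin{thebibliography}{99}\small
\bibitem{AGHH} S. Albeverio, F. Gesztesy, R. H\o egh-Krohn and H. Holden, \emph{Solvable Models in Quantum Mechanics}, Springer, 1988.
\bibitem{BK1} J. Behrndt and A. Khrabustovskyi, Construction of self-adjoint differential operators with prescribed spectral properties, arXiv:1911.04781.
\bibitem{BK2} J. Behrndt and A. Khrabustovskyi, Singular Schr\"odinger operators with prescribed spectral properties, arXiv:2106.07184.
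\bibitem{BDY} M. Braverman, X. Dai and J. Yan, The classical Weyl law for Schr\"odinger operators on complete Riemannian manifolds, arXiv:2605.07200.
\bibitem{BMS} M. Braverman, O. Milatovic and M. Shubin, Essential self-adjointness of Schr\"odinger-type operators on manifolds, \emph{Russian Math. Surveys} 57 (2002), 641--692.
\bibitem{CdV} Y. Colin de Verdi\`ere, Construction de laplaciens dont une partie finie du spectre est donn\'ee, \emph{Ann. Sci. \'Ecole Norm. Sup.} 20 (1987), 599--615.
\bibitem{CGK} J.-M. Combes, F. Germinet and A. Klein, Generalized eigenvalue-counting estimates for the Anderson model, \emph{J. Stat. Phys.} 135 (2009), 201--216.
\bibitem{DY} X. Dai and J. Yan, Weyl law for Schr\"odinger operators on noncompact manifolds, heat kernel, and Karamata--Hardy--Littlewood theorem, arXiv preprint, April 2025.
\bibitem{GL} I. M. Gel'fand and B. M. Levitan, On the determination of a differential equation from its spectral function, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 15 (1951), 309--360.
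\bibitem{HS} E. M. Harrell and J. Stubbe, On trace identities and universal eigenvalue estimates for some partial differential operators, \emph{Trans. Amer. Math. Soc.} 349 (1997), 1797--1809.
\bibitem{HSS} R. Hempel, L. Seco and B. Simon, The essential spectrum of Neumann Laplacians on some bounded singular domains, \emph{J. Funct. Anal.} 102 (1991), 448--483.
\bibitem{Loh} J. Lohkamp, Discontinuity of geometric expansions, \emph{Comment. Math. Helv.} 71 (1996), 213--228.
\bibitem{Min} N. Minami, Local fluctuation of the spectrum of a multidimensional Anderson tight binding model, \emph{Comm. Math. Phys.} 177 (1996), 709--725.
\bibitem{Mor} C. S. Morawetz, Time decay for the nonlinear Klein--Gordon equation, \emph{Proc. Roy. Soc. London A} 306 (1968), 291--296.
\bibitem{Muk} M. Mukherjee, An approximate inverse spectral theorem for manifolds of constant negative curvature, arXiv:2603.21240.
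\bibitem{Pav} B. S. Pavlov, The theory of extensions and explicitly-soluble models, \emph{Russian Math. Surveys} 42:6 (1987), 127--168.
\bibitem{roz} G. V. Rozenbljum, Asymptotics of the eigenvalues of the Schr\"odinger operator, \emph{Math. USSR-Sb.} 22 (1974), 349--371.
\bibitem{SW} B. Simon and T. Wolff, Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians, \emph{Comm. Pure Appl. Math.} 39 (1986), 75--90.
\bibitem{Tropp} J. A. Tropp, User-friendly tail bounds for sums of random matrices, \emph{Found. Comput. Math.} 12 (2012), 389--434.
\bibitem{weyl} H. Weyl, \"Uber die asymptotische Verteilung der Eigenwerte, \emph{Nachr. Ges. Wiss. G\"ottingen} (1911), 110--117.
\end{thebibliography}
\end{document}
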